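\documentclass{article}
\usepackage{fullpage,amssymb,amsmath,amsthm,algorithm,algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}

\title{Polynomial growth in Gaussian elimination at the cost of partial pivoting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized pivoting strategy for Gaussian elimination whose growth factor is polynomial in $n$ on every nonsingular $n\times n$ matrix. The expected cost of the factorization, pivot search included, is $(\frac23+o(1))n^3$ operations in exact arithmetic. Previous pivoting strategies of cubic cost guarantee at best the bound $n^{O(\log n)}$ that Wilkinson proved for complete pivoting in 1961. Our strategy bisects the set of pivots recursively by volume sampling and keeps a pool of spare indices at each level. The analysis is carried out for skew-symmetric matrices. It therefore also shows that every nonsingular skew-symmetric matrix has a block $LDL^T$ factorization with polynomial growth, and finds one in $O(n^3\log^2 n)$ operations.
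\end{abstract}

\section{Introduction}\label{sec:intro}

Dense linear systems are usually solved by Gaussian elimination, with rows and columns interchanged to keep the intermediate entries small. The size of those entries governs the backward error \cite{Wil}. Partial pivoting adds almost nothing to the $\frac23n^3$ operations of elimination, but it lets entries grow by a factor $2^{n-1}$. Complete pivoting searches the whole remaining matrix at each step, and its worst case is still superpolynomial \cite{SU}. This leaves a basic question. Can a pivoting strategy guarantee polynomial growth without raising the cost above $O(n^3)$?

\vspace*{.3cm}
We use the following standard notions.

\begin{definition}\label{def:growth}[growth factor]
Fix an order of the rows and columns of a nonsingular $A\in\R^{n\times n}$ in which no zero pivot occurs. Let $A_k$ be the Schur complement after $k$ steps, with $A_0=A$, and let $\pi_k$ be the $k$th pivot. The \textit{growth factor} is $\rho=\max_k\|A_k\|_{\max}/\|A\|_{\max}$.
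\end{definition}

\begin{definition}\label{def:skew}[skew pivot order]
Let $K$ be real, nonsingular and skew-symmetric of order $2n$. A \textit{skew pivot order} is a chain of index sets $\emptyset=P_0\subset P_1\subset\dots\subset P_n$ with $|P_k|=2k$ and $K[P_k,P_k]$ nonsingular. Write $K_k$ for the Schur complement of $K[P_k,P_k]$. The $k$th pivot block is $\bigl(\begin{smallmatrix}0&\pi_k\\-\pi_k&0\end{smallmatrix}\bigr)$, and the growth factor is $\max_k\|K_k\|_{\max}/\|K\|_{\max}$.
\end{definition}

The second definition describes the block $LDL^T$ factorization used for skew-symmetric systems and Pfaffians \cite{Bun}. It contains the first. Indeed, for
\begin{equation}\label{eq:dilation}
K=\begin{pmatrix}0&A\\-A^T&0\end{pmatrix},
\end{equation}
each nonsingular pivot block pairs a row of $A$ with a column of $A$, and $K_k$ has the form \eqref{eq:dilation} with $A_k$ in place of $A$.

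\vspace*{.3cm}
We pursue two aims. The first is to construct a skew pivot order with polynomial growth in nearly cubic time. The second is to apply this construction to small panels of a general matrix, so that the entire pivot search costs $o(n^3)$. Together they answer the question above affirmatively, with a Las Vegas algorithm. The next four subsections describe the method, the bounds, earlier work and our notation.

\subsection{Pooled Approach}
A natural way to order a set of pivots is to choose a first half of large volume and recurse on both halves. The difficulty is that a recursive call sees only its own block, while its pivots act on the whole matrix. Passing from a square block to the whole matrix can lose a polynomial factor. Over $\log n$ levels, these losses give the bound $n^{O(\log n)}$ again.

\vspace*{.3cm}
We give each call a \textit{pool} of up to twice as many indices as it will eliminate. The set to be eliminated is always an exact volume sample from the pool. The main step, \textbf{Split}, divides such a sample into two parts that both keep this property. With spare indices available, each level loses only a constant factor in expectation. Table \ref{tab:summary} compares the outcome with known strategies.

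\begin{table}[h]
\centering
\begin{tabular}{l|c|c}
\textbf{Strategy} & \textbf{Growth bound} & \textbf{Cost of pivot search}\\ \hline
Partial pivoting & $2^{n-1}$ & $O(n^2)$\\
Complete and rook pivoting \cite{Wil,Fos,SU} & $n^{O(\log n)}$, not polynomial & $O(n^3)$\\
Randomized complete pivoting \cite{MG} & $n^{O(\log n)}$ & $o(n^3)$\\
Best row order \cite{SU} & polynomial & NP-hard\\ \hline
\textbf{Order}, also for skew matrices (Theorem \ref{thm:skew}) & $O(n^{6.1})$ in expectation & $O(n^3\log^2n)$\\
\textbf{PoolLU} (Theorem \ref{thm:main}) & $n^{17}$ & $O(n^3/\log^2n)$
\end{tabular}
\caption{Worst-case guarantees for pivoting strategies. Elimination on a general matrix takes a further $\frac23n^3+O(n^2)$ operations.}
\label{tab:summary}
\end{table}

\subsection{Detailed Bounds}
The main results are proved in Section \ref{sec:random}.
\begin{itemize}
\item Theorem \ref{thm:skew} treats any nonsingular skew-symmetric $K$ of order $2n$. In $O(n^3\log^2n)$ operations it finds a skew pivot order such that, for every $k$,
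\[
\E\|K_{k-1}\|_F\le30n^{4.1}\|K\|_F,\qquad \E\,\frac{\|K_{k-1}\|_F}{|\pi_k|}\le30n^{2.6}.
\]
\item Theorem \ref{thm:main} treats any nonsingular $A$ of sufficiently large order $n$. It computes an $LU$ factorization of a row and column permutation of $A$ with $\rho\le n^{17}$ and $\|L\|_{\max}\le n^5$. These bounds always hold, and the expected cost is $(\frac23+O(1/\log^2n))n^3$.
\end{itemize}
In the skew-symmetric case we know of no earlier proof that an order with polynomial growth even exists.

\vspace*{.3cm}
All results are in exact real arithmetic. Arithmetic operations, comparisons, square roots, and uniform or Gaussian draws have unit cost. We have not optimized the exponents, and we do not analyze rounding errors in the pivot search.

\subsection{Related Work}
Wilkinson \cite{Wil} proved the quasi-polynomial bound for complete pivoting, and Foster \cite{Fos} proved one for rook pivoting. Melgaard and Gu \cite{MG} used sketching to obtain a bound of the same type at nearly the cost of partial pivoting. The closest work is that of Shah and Urschel \cite{SU}. They show that complete and rook pivoting do have quasi-polynomial growth in the worst case. They also show that every nonsingular matrix has a row order with polynomial growth, and that finding the best row order is NP-hard. Pivoting for skew-symmetric matrices goes back to Bunch \cite{Bun}.

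\vspace*{.3cm}
Polynomial bounds are also known when the input is random \cite{HT,Urs}, randomly perturbed \cite{SST}, or multiplied by Haar matrices \cite{DGR}. Here the input is arbitrary, and the matrix we factor differs from it only by permutations.

\vspace*{.3cm}
Volume sampling was introduced in \cite{DRVW}, and its two-sided form was used for cross approximation in \cite{ZO,CK}. Nested couplings of determinantal measures, and of truncations of strongly Rayleigh measures, are known to exist by stochastic domination \cite{Lyo,BBL}. Sampling inside a small random superset appears in \cite{Der,AD}. Our top level follows block elimination with rank-revealing panels \cite{KDGG}. Other tools are credited where they are used.

\subsection{Notations}
\begin{itemize}
\item $M[I,J]$ is the submatrix with rows $I$ and columns $J$, and a colon selects all indices.
\item $F+i$ and $F-i$ stand for $F\cup\{i\}$ and $F\setminus\{i\}$.
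\item $K/P$ is the Schur complement of $K[P,P]$ in $K$, and $S/B$ is that of a submatrix $B$ in $S$. In sums and products, Schur complements are padded with zeros to their original size.
\item $\sigma_1\ge\sigma_2\ge\cdots$ are singular values, and $\|\cdot\|_{\max}$ is the largest absolute entry.
\item $e_j(\lambda)$ is the $j$th elementary symmetric function of a list $\lambda$. For a matrix $S$ we put $e_j(S)=e_j(\sigma_1^2,\sigma_2^2,\dots)$. By Cauchy--Binet this is the sum of the squared $j\times j$ minors of $S$.
\end{itemize}

\section{Pooled Elimination}\label{sec:pool}

Let $K$ be as in Definition \ref{def:skew}, and put $d(T)=\det K[T,T]$, with $d(\emptyset)=1$. This number is nonnegative, and it vanishes if $|T|$ is odd. Define
\[
d^+(T)=\sum_{\{x,y\}}d(T+x+y),
\]
where $\{x,y\}$ runs over all pairs of indices of $K$ outside $T$. For disjoint sets $F$ (the fixed indices) and $C$ (the pool), let
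\begin{equation}\label{eq:ZY}
Z_t(F,C)=\sum_{\substack{F\subseteq T\subseteq F\cup C\\|T|=2t}}d(T),\qquad
Y_t(F,C)=\sum_{\substack{F\subseteq T\subseteq F\cup C\\|T|=2t-2}}d^+(T).
\end{equation}
When $Z_t(F,C)>0$, the \textit{volume distribution} $\mu_t(F,C)$ gives probability $d(T)/Z_t(F,C)$ to each set in the first sum. We then also define
\[
\Psi_t(F,C)=Y_t(F,C)/Z_t(F,C).
\]
The pair $\{x,y\}$ may lie outside the pool, so $\Psi_t$ records how much of the matrix the pool misses.

\vspace*{.3cm}
Suppose $|P|=2p$ and $d(P)>0$. Schur's formula gives $d(P\cup T)=d(P)\det (K/P)[T,T]$ for $T$ disjoint from $P$. Consequently
\begin{equation}\label{eq:schur}
d^+(P)=\tfrac12d(P)\|K/P\|_F^2,\qquad Z_{p+j}(P,C)=d(P)\,e_j(\lambda),
\end{equation}
where $\pm\sqrt{-\lambda_1},\pm\sqrt{-\lambda_2},\dots$ are the nonzero eigenvalues of $(K/P)[C,C]$.

\vspace*{.3cm}
For a nonnegative list, the sequence $e_j$ starts at $e_0=1$, has no internal zeros, and is log-concave by Newton's inequalities. Thus, for $1\le s\le t$,
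\begin{equation}\label{eq:newton}
e_{s-1}e_t\le e_{t-1}e_s,\qquad e_t^{1/t}\le e_s^{1/s}.
\end{equation}
These inequalities lead to two monotonicity properties.

\begin{lemma}\label{lem:mono}
Let $1\le s\le t$, and suppose $Z_s(F,C)$ and $Z_t(F,C)$ are positive.
\begin{enumerate}
\item[(a)] Each $i\in C$ is at least as likely to belong to a sample from $\mu_t(F,C)$ as to one from $\mu_s(F,C)$.
\item[(b)] If $|F|\le2s-2$, then $\Psi_s(F,C)\le\Psi_t(F,C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that for every real skew-symmetric matrix, all disjoint $F,C$, and $i\notin F\cup C$,
\begin{equation}\label{eq:mono}
Z_s(F+i,C)\,Z_t(F,C)\le Z_t(F+i,C)\,Z_s(F,C).
\end{equation}
Take $F=\emptyset$ first. Let $M$ be the principal submatrix on $C+i$, so that $\det(I+zM)=\prod_a(1+z^2\lambda_a)$ with $\lambda_a>0$. The symmetric part of $(I+zM)^{-1}$ is $(I-z^2M^2)^{-1}$. The spectral theorem therefore gives $c_a\ge0$ with
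\[
1-(I+zM)^{-1}[i,i]=\sum_ac_a\frac{z^2\lambda_a}{1+z^2\lambda_a}.
\]
After multiplication by $\det(I+zM)$, the left side becomes $\sum_{T\ni i}z^{|T|}d(T)$. Hence
\[
Z_j(\{i\},C)=\sum_ac_a\lambda_af^a_{j-1},
\]
where $f^a_j$ is the $j$th elementary symmetric function of the list with $\lambda_a$ omitted. Since $e_j(\lambda)=f^a_j+\lambda_af^a_{j-1}$, applying \eqref{eq:newton} to $f^a$ gives $f^a_{s-1}e_t(\lambda)\le f^a_{t-1}e_s(\lambda)$. Multiply by $c_a\lambda_a$, sum over $a$, and substitute $e_j(\lambda)=Z_j(\{i\},C)+Z_j(\emptyset,C)$. This proves \eqref{eq:mono} for $F=\emptyset$.

For general $F$, multiply the rows and columns in $F$ by $\sqrt w$ and apply the case just proved to the pool $F\cup C$. Dividing each factor by $w^{|F|}$ and letting $w\to\infty$ gives \eqref{eq:mono}.

\vspace*{.3cm}
Part (a) is \eqref{eq:mono} for the pool $C-i$, because $Z_j(F,C)=Z_j(F+i,C-i)+Z_j(F,C-i)$.

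For (b), fix a pair $\{x,y\}$ and enlarge $K$ by indices $\tilde x,\tilde y$ whose rows and columns duplicate those of $x,y$. Then $d(T+\tilde x+\tilde y)$ equals $d(T+x+y)$ if $x,y\notin T$, and is zero otherwise. The pair thus contributes $Z_j(F+\tilde x+\tilde y,C)$ to $Y_j(F,C)$. It suffices to prove
\[
Z_s(F+\tilde x+\tilde y,C)\,Z_t(F,C)\le Z_t(F+\tilde x+\tilde y,C)\,Z_s(F,C)
\]
for every skew-symmetric matrix on the enlarged index set. By continuity we may assume that all principal minors of even order are nonzero. Then $Z_s(F+\tilde x,C)$ and $Z_t(F+\tilde x,C)$ are positive. Multiply \eqref{eq:mono} for $(F,\tilde x)$ by \eqref{eq:mono} for $(F+\tilde x,\tilde y)$, and cancel these two factors.
\end{proof}

We can now state the algorithm. A call to \textbf{Order} receives the set $P$ of earlier pivots, a pool $C$, and a target $T$ with $P\subset T\subseteq P\cup C$. Its task is to order $T\setminus P$. We call the indices in $C\setminus T$ \textit{spare}. The first call has $P=\emptyset$ and $C=T=\{1,\dots,2n\}$.

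\begin{algorithm}[H]
\caption{$\textbf{Order}(P,C,T)$. Lists the pivot blocks that lead from $P$ to $T$.}
\label{alg:order}
\begin{algorithmic}[1]
\STATE Let $|P|=2p$, $|T|=2t$ and $r=t-p$.
\STATE If $r=1$, output the pair $T\setminus P$ and return.
\STATE $(P',C')=\textbf{Split}(P,C,T,p+\lceil r/2\rceil)$.
\STATE Call $\textbf{Order}(P,\textbf{Trim}(P,C,P'),P')$. \COMMENT{left call}
\STATE Call $\textbf{Order}(P',\textbf{Trim}(P',C',T),T)$. \COMMENT{right call}
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]
\caption{$\textbf{Trim}(P,C,T)$. Returns a pool of size at most $2|T\setminus P|$.}
\label{alg:trim}
\begin{algorithmic}[1]
\STATE While $|C\setminus T|>|T\setminus P|$, remove from $C$ a uniformly random element of $C\setminus T$.
\STATE Return $C$.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]
\caption{$(P',C')=\textbf{Split}(P,C,T,s)$. Finds $P\subset P'\subset T$ with $|P'|=2s$, and a pool for $T\setminus P'$.}
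\label{alg:split}
\begin{algorithmic}[1]
\STATE Set $F=P$ and let $|T|=2t$.
\LOOP
\STATE For each $i\in C$, compute its inclusion probabilities $a_i$ under $\mu_s(F,C)$ and $b_i$ under $\mu_t(F,C)$.
\STATE Let $C_0=\{i\in C:0<a_i<1\}$. If $C_0$ is empty, leave the loop.
\STATE If $a_i=b_i$ for some $i\in C_0$, select the least such $i$. Otherwise select $i\in C_0$ with probability proportional to $\alpha_i=a_i(1-a_i)/(b_i-a_i)$.
\STATE Remove $i$ from $C$. If $i\in T$, add $i$ to $F$.
\ENDLOOP
\STATE Move every $i\in C$ with $a_i=1$ into $F$, and return $(F,C)$.
\end{algorithmic}
\end{algorithm}

Recomputing the inclusion probabilities in each round of \textbf{Split} would take quartic time in total, so we update them. The idea of maintaining the characteristic polynomial of a generic matrix by fast polynomial arithmetic comes from \cite{FS,KS}. We prove the version we need directly.

\begin{proposition}\label{prop:update}
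Replace $K$ by $DKD$, where $D$ is diagonal with independent entries uniform in $[1,\sqrt2]$. Then, with probability one, the following holds whenever $d(P)>0$ and the initial pool has $m\ge2$ elements. Given $(K/P)[C,C]$, the probabilities in \textbf{Split} can be computed with $O(m^3)$ operations of preprocessing and $O(m^2\log^2m)$ operations per round, as long as they are defined.
\end{proposition}

\begin{proof}
For the current state $(F,C)$, let $H=(F\setminus P)\cup C$, and let $E$ be the diagonal indicator matrix of $C$ in $H$. Put
\[
R(z)=(K/P)[H,H]+zE,\qquad \chi(z)=\det R(z),\qquad N(z)=\operatorname{adj}R(z).
\]
Expanding the determinant gives
\[
d(P)\chi(z)=\sum_jZ_j(F,C)\,z^{|F|+|C|-2j},
\]
which is not the zero polynomial. For $i\in C$, the entry $N_{ii}$ is the corresponding polynomial for $(F,C-i)$. All inclusion probabilities can therefore be read from $\chi$ and these entries. Write $\chi=z^a\chi_0$ with $\chi_0(0)\ne0$.

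\vspace*{.3cm}
\textit{Simple roots.} The polynomial $f(x)=\sum_{T\subseteq C}d(F\cup T)\prod_{i\in T}x_i$, formed before scaling, has degree at most one in each variable. It is therefore squarefree. With $w_i=D_{ii}^2$, the polynomial $\chi$ equals $z^{|C|}f(w/z)$ up to a factor independent of $z$. The substitution $x\mapsto x/z$ is an automorphism of $\R[z,z^{-1},x]$, so by Gauss's lemma $\chi_0$ is squarefree over $\R(w)$. Its discriminant and extreme coefficients are nonzero functions of $w$ that vanish on a null set. There are finitely many states, so almost surely $\chi_0$ has simple roots in all of them.

Draw one Gaussian vector, and let $v$ be its restriction to the current pool, extended by zero. At a root $\zeta$ of $\chi_0$ we have $\sum_{i\in C}N_{ii}(\zeta)=\chi'(\zeta)\ne0$. Thus $v^TN(\zeta)v$ is a nonzero polynomial in $v$. Almost surely, $v^TNv$ is invertible modulo $\chi_0$ in every state.

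\vspace*{.3cm}
\textit{Recovering entries.} We maintain $\chi$, the polynomials $y_j=(Nv)_j$ for $j\in C$, and the matrix $R(1)^{-1}$. At each root of $\chi_0$, the adjugate has rank at most one. Also $R(z)^T=-R(-z)$. Hence, for $j,l\in C$,
\begin{equation}\label{eq:rankone}
N_{jl}(z)\sum_{i\in C}v_iy_i(z)\equiv(-1)^{|H|-1}y_j(z)\,y_l(-z)\pmod{\chi_0}.
\end{equation}
This determines $N_{jl}$ modulo $\chi_0$.

For real $z>0$ and real $x$, skew-symmetry gives $x^TR(z)x=z\|Ex\|_2^2$. A null vector of $R(z)$ would satisfy $Ex=0$ and so be a null vector for every $z$, contradicting $\chi\not\equiv0$. Thus $R(z)$ is invertible, and the same identity gives $\|ER(z)^{-1}E\|_2\le1/z$. The Laurent polynomial
\[
g=z^{1-a}N_{jl}=z\chi_0\,R^{-1}[j,l]
\]
therefore satisfies $|g|\le|\chi_0|$ on $(0,\infty)$. So $g$ is a polynomial of degree at most $\deg\chi_0$. Since $\chi_0(1)\ne0$, it is determined by its residue modulo $\chi_0$ and its value at $1$. After $O(1)$ modular inversions per round, each entry $N_{jl}$ thus costs $O(1)$ multiplications and divisions of polynomials of degree $O(m)$.

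\vspace*{.3cm}
\textit{Updates.} If $i$ is discarded, Jacobi's identity for the minors of the adjugate gives the new data
\[
\chi^-=N_{ii},\qquad y_j^-=(y_jN_{ii}-N_{ji}y_i)/\chi.
\]
If $i$ moves to $F$, then $z$ is subtracted from the entry $(i,i)$ of $R$. The new data are then
\[
\chi^+=\chi-zN_{ii},\qquad y_j^+=y_j-N_{ji}v_i-zy_j^-.
\]
In both cases $R(1)^{-1}$ is updated in $O(m^2)$ operations.

A round needs only the diagonal and one column of $N[C,C]$. It therefore uses $O(m)$ polynomial multiplications and divisions, each of cost $O(m\log^2m)$, and $O(1)$ modular inversions, each of cost $O(m^2)$ \cite{GG}. Initially $E=I$, so $\chi$ is a characteristic polynomial and can be found in $O(m^3)$ operations. The coefficients of $Nv$ then follow from $RNv=\chi v$ by $m$ matrix-vector products.
\end{proof}

\section{Relationship to Other Strategies}\label{sec:relation}

Three comparisons explain the design of \textbf{Order}. None of them is used in the proofs.

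\vspace*{.3cm}
When one pivot remains in a call, $\mu_t(P,C)$ chooses an entry of $(K/P)[C,C]$ with probability proportional to its square. For the matrix \eqref{eq:dilation} this is the rule of randomly pivoted LU \cite{GW}, restricted to the pool. The higher levels of the recursion decide which entries that rule may see.

\vspace*{.3cm}
If \textbf{Trim} removed every spare index, \textbf{Order} would be recursive volume sampling of square blocks. The loss in Lemma \ref{lem:trim} would then be of order $r^2$ per level, and our analysis would give only $n^{O(\log n)}$.

\vspace*{.3cm}
Finally, \textbf{Split} constructs a nested coupling of $\mu_s$ and $\mu_t$, of the kind studied in \cite{Lyo,BBL}. Correct marginals alone would not suffice for our argument. The right call needs the conditional law of $T$ to be a volume distribution again, and it needs $\Psi_t$ not to increase in expectation. Both hold because the rule for selecting $i$ never consults the unrevealed part of $T$.

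\section{Panel Deterministic Bounds}\label{sec:panel}

To bring the cost of the search below that of elimination, we will apply \textbf{Order} only to $b\times b$ blocks with $b=o(n)$, chosen with the help of a sketch. The next proposition transfers bounds from such a block to the whole matrix. It is a square-block variant of the structural bounds for sketched QR and LU in \cite{HMT,DGR}.

\begin{proposition}\label{prop:panel}
Let $S\in\R^{m\times m}$ be nonsingular, let $1\le b<m$, and let $Q$ hold the first $b$ left singular vectors of $S$. Let $\Omega\in\R^{b\times m}$ satisfy $\|\Omega\|_2\le1$, and put $\hat S=\Omega S$. Suppose that $I,J$ have size $b$ and that $\hat S[:,J]$ and $B=S[I,J]$ are nonsingular. Define
\[
V=\hat S[:,J]^{-1}\hat S,\qquad X=S[:,J]B^{-1},\qquad W=B^{-1}S[I,:].
\]
If $\|V\|_2$, $\|X\|_2$ and $\|(\Omega Q)^{-1}\|_2$ are at most $\gamma$, then
\begin{equation}\label{eq:panel}
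\|S/B\|_2\le8\gamma^3\sigma_{b+1}(S),\qquad\|W\|_2\le5\gamma^5.
\end{equation}
Moreover, if $j$ pivots inside $B$ leave the Schur complements $B_j$ of $B$ and $S_j$ of $S$, then
\begin{equation}\label{eq:inside}
S_j=XB_jW+S/B.
\end{equation}
\end{proposition}

\begin{proof}
Note that $\gamma\ge1$. Let $E_I,E_J$ consist of the columns $I,J$ of the identity matrix $I_m$, and put $\Pi=I_m-E_JV$. Then $\hat S\Pi=0$ and $\|\Pi\|_2\le2\gamma$. If $\hat Sw=0$, then
\[
(\Omega Q)Q^TSw=-\Omega(I_m-QQ^T)Sw,
\]
so $\|Sw\|_2\le(1+\gamma)\sigma_{b+1}(S)\|w\|_2$. We conclude that
\[
S=S[:,J]V+S\Pi,\qquad\|S\Pi\|_2\le4\gamma^2\sigma_{b+1}(S).
\]
The matrix $I_m-XE_I^T$ annihilates $S[:,J]$. Therefore $S/B=(I_m-XE_I^T)S=(I_m-XE_I^T)S\Pi$, which gives the first bound.

\vspace*{.3cm}
With $\Sigma=\operatorname{diag}(\sigma_1(S),\dots,\sigma_b(S))$, we have
\begin{equation}\label{eq:gram}
\hat S\hat S^T\succeq(\Omega Q)\Sigma^2(\Omega Q)^T.
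\end{equation}
Hence $\sigma_b(\hat S)\ge\sigma_b(S)/\gamma$. On the other hand, $\hat S=\Omega XBV$ gives $\sigma_b(\hat S)\le\gamma^2\sigma_b(B)$. Thus $\|B^{-1}\|_2\le\gamma^3/\sigma_b(S)$, and the second bound follows from $W=V+B^{-1}E_I^TS\Pi$.

\vspace*{.3cm}
For \eqref{eq:inside}, let $I',J'$ be the rows and columns of the $j$ pivots. In the formula $S_j=S-S[:,J']B[I',J']^{-1}S[I',:]$, substitute $S=XBW+S/B$, $S[:,J']=XB[:,J']$ and $S[I',:]=B[I',:]W$.
\end{proof}

Iterating \eqref{eq:panel} directly would lose a polynomial factor per panel. A block form of Wilkinson's determinant argument \cite{Wil} prevents these losses from accumulating.

\begin{proposition}\label{prop:wilkinson}
Let $S^{(0)}=A$ be nonsingular of order $n$, and let $S^{(i+1)}=S^{(i)}/B^{(i)}$ for $0\le i<\tau$. Suppose that each $B^{(i)}$ is a $b\times b$ submatrix of $S^{(i)}$ with $(\det B^{(i)})^2\ge\kappa^{-b}e_b(S^{(i)})$. If $(\tau+1)b\le n$, then
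\[
\sigma_b(S^{(\tau)})^2\le\kappa^{1+\frac12+\dots+\frac1\tau}\,\frac{\e n}{b}\,\|A\|_2^2.
\]
\end{proposition}

\begin{proof}
Put $g_j(S)=e_{jb}(S)^{1/(jb)}$, which is nonincreasing in $j$ by \eqref{eq:newton}. Take $S=S^{(i)}$ and $B=B^{(i)}$. Each minor of $S/B$, multiplied by $\det B$, is up to sign a distinct minor of $S$. Thus $(\det B)^2e_{jb}(S/B)\le e_{(j+1)b}(S)$, and
\[
g_j(S/B)^j\le\kappa\,\frac{g_{j+1}(S)^{j+1}}{g_1(S)}\le\kappa\,g_{j+1}(S)^j.
\]
Applying this for $j=1,\dots,\tau$ gives $g_1(S^{(\tau)})\le\kappa^{1+\dots+1/\tau}g_{\tau+1}(A)$. To finish, use $\sigma_b^2\le g_1$ and $g_{\tau+1}(A)\le g_1(A)\le\binom nb^{1/b}\|A\|_2^2$.
\end{proof}

\section{Application of Randomness}\label{sec:random}

We first analyze \textbf{Split} and \textbf{Trim}, and deduce the growth bound for \textbf{Order}. We then choose the panels of Section \ref{sec:panel} at random to obtain the main theorem.

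\begin{lemma}\label{lem:split}
Let $|P|=2p$, $d(P)>0$ and $p<s<t$. Suppose that $T\sim\mu_t(P,C)$. Then \textbf{Split} is well defined, and its output has the following properties.
\begin{enumerate}
\item[(a)] Given $(P',C')$, the law of $T$ is $\mu_t(P',C')$.
\item[(b)] The law of $P'$ is $\mu_s(P,C)$.
\item[(c)] $\E\,\Psi_t(P',C')\le\Psi_t(P,C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show by induction that at the start of each round $Z_s(F,C)>0$, and that $T$ has law $\mu_t(F,C)$ given the past states. Initially, $Z_s>0$ follows from $Z_t>0$ by \eqref{eq:schur}. Lemma \ref{lem:mono}(a) gives $a_i\le b_i$, so the selection rule makes sense.

That rule uses only $(F,C)$ and fresh randomness. A selected $i$ therefore lies in $T$ with probability $b_i$, and conditioning on the outcome gives the distribution $\mu_t$ of the new state. Both outcomes keep $Z_s$ positive, because $0<a_i<1$. This completes the induction. The indices moved after the loop have $a_i=b_i=1$, so moving them does not change the law of $T$. This proves (a).

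\vspace*{.3cm}
For (b), fix a set $H$ of positive probability under the current $\mu_s(F,C)$, and let $\xi_i$ indicate whether $i\in H$. Selecting $i$ multiplies the probability of $H$ by $\xi_i/a_i$ if $i\in T$, and by $(1-\xi_i)/(1-a_i)$ otherwise. The expected multiplier is
\[
b_i\frac{\xi_i}{a_i}+(1-b_i)\frac{1-\xi_i}{1-a_i}=1+\frac{b_i-a_i}{a_i(1-a_i)}\,(\xi_i-a_i).
\]
This equals $1$ when $a_i=b_i$. When $i$ is selected at random, its average is
\[
1+\frac{\sum_{i\in C_0}(\xi_i-a_i)}{\sum_{i\in C_0}\alpha_i}=1.
\]
Here we used that $\sum_{i\in C}\xi_i=2s-|F|=\sum_{i\in C}a_i$, and that $\xi_i=a_i$ for $i\in C\setminus C_0$. Sets of probability zero keep probability zero. Thus the distribution $\mu_s(F,C)$ is a martingale. The pool shrinks in each round, so the loop ends, and $\mu_s(F,C)$ is then the point mass at $P'$. Taking expectations gives (b).

\vspace*{.3cm}
For (c), both sums in \eqref{eq:ZY} split into their values at $(F+i,C-i)$ and $(F,C-i)$. An outcome with values $Z',Y'$ has probability $Z'/Z_t(F,C)$. So the expected value of $\Psi_t$ after a round is
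\[
\sum_{\text{outcomes with }Z'>0}\frac{Z'}{Z_t(F,C)}\cdot\frac{Y'}{Z'}\le\Psi_t(F,C).
\]
The final move leaves $Z_t$ unchanged and cannot increase $Y_t$.
\end{proof}

\begin{lemma}\label{lem:trim}
Suppose that $T\sim\mu_t(P,C)$, and that \textbf{Trim} reduces the number of spare indices from $u_0$ to $u_1$ and returns $C^*$. Given $C^*$, the law of $T$ is $\mu_t(P,C^*)$. Moreover,
\[
\E\,\Psi_t(P,C^*)\le\frac{(u_0+1)(u_0+2)}{(u_1+1)(u_1+2)}\,\Psi_t(P,C).
\]
\end{lemma}

\begin{proof}
Consider one removal when there are $u$ spare indices. For $i\in C\setminus T$, the pair $(T,i)$ has probability $d(T)/(uZ_t(P,C))$. Hence $i$ is removed with probability $Z_t(P,C-i)/(uZ_t(P,C))$, and given $i$ the law of $T$ is $\mu_t(P,C-i)$. Each set counted in $Y_t(P,C)$ omits exactly $u+2$ elements of $C$. Therefore
\[
\E\,\Psi_t(P,C-i)\le\frac{\sum_{i\in C}Y_t(P,C-i)}{uZ_t(P,C)}=\frac{u+2}{u}\,\Psi_t(P,C).
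\]
Multiply these factors for $u=u_1+1,\dots,u_0$.
\end{proof}

The first main result comes from following two quantities down the recursion. One is $\Psi_t$, which compares the whole matrix with the pool. The other measures the size of the entries within the pool.

\begin{theorem}\label{thm:skew}
Let $K$ be a real nonsingular skew-symmetric matrix of order $2n$. Apply \textbf{Order} after the scaling of Proposition \ref{prop:update}. With probability one this produces a skew pivot order for $K$ in $O(n^3\log^2(2n))$ operations. For $1\le k\le n$,
\[
\E\|K_{k-1}\|_F\le30n^{4.1}\|K\|_F,\qquad\E\,\frac{\|K_{k-1}\|_F}{|\pi_k|}\le30n^{2.6}.
\]
In particular, the expected growth factor is at most $60n^{6.1}$.
\end{theorem}

\begin{proof}
The scaling multiplies each entry of each Schur complement by a factor in $[1,2]$. It is therefore enough to condition on $D$ and prove the two bounds for the scaled matrix, still called $K$, with $15$ in place of $30$.

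By Lemmas \ref{lem:split} and \ref{lem:trim} and induction, every call satisfies $d(P)>0$ and $|C|\le4r$, and its target $T$ has law $\mu_t(P,C)$ given $(P,C)$. In particular, the output is a skew pivot order.

Fix $k$ and follow the calls with $p<k\le t$. Their parameters $p,t$ are not random, and there are at most $\Delta=\lceil\log_2n\rceil$ transitions between them. For such a call put
\[
q=k-p,\qquad\Psi=\Psi_t(P,C),\qquad\Phi=\left(\frac{Z_k(P,C)}{d(P)}\right)^{1/q}.
\]
In the first call, \eqref{eq:schur} and $e_k\le e_1^k/k!$ give
\begin{equation}\label{eq:root}
\Psi=\binom{2n}{2}\le2n^2,\qquad\Phi\le\frac{\e}{2k}\|K\|_F^2.
\end{equation}
In the last call $p=k-1$ and $t=k$, so $Y_k(P,C)=d^+(P)$. By \eqref{eq:schur},
\begin{equation}\label{eq:leaf}
\|K_{k-1}\|_F^2=2\Psi\Phi.
\end{equation}
We now bound the next values $\Psi',\Phi'$ along the path, conditionally on $(P,C)$. Write $h=\lceil r/2\rceil$ and $s=p+h$.

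\vspace*{.3cm}
\textit{Left call.} Lemma \ref{lem:mono}(b) gives $\Psi_s(P,C)\le\Psi$. The new target leaves at most $4r-2h\le6h$ spare indices, and \textbf{Trim} stops at $2h$. Lemma \ref{lem:trim} therefore loses a factor of at most $9$. Since $P$ is unchanged and the pool only shrinks, $\Phi$ cannot increase. Thus
\begin{equation}\label{eq:left}
\E\Psi'\le9\Psi,\qquad\Phi'\le\Phi.
\end{equation}

\textit{Right call.} Put $r'=r-h\ge1$ and $q'=q-h\ge1$. After \textbf{Split} there are at most $2r\le4r'+2$ spare indices, and \textbf{Trim} stops at $2r'$. The factor in Lemma \ref{lem:trim} is at most $2(4r'+3)/(2r'+1)\le14/3$. By Lemma \ref{lem:split}(c), \textbf{Split} itself loses nothing.

To bound $\Phi'$, note that the new pool lies in $C\setminus P'$. By Lemma \ref{lem:split}(b) and \eqref{eq:schur},
\[
\E(\Phi')^{q'}\le\E\,\frac{Z_k(P',C\setminus P')}{d(P')}
\le\binom{2q}{2h}\frac{Z_k(P,C)}{Z_s(P,C)}
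=\binom{2q}{2q'}\frac{e_q(\lambda)}{e_h(\lambda)}.
\]
The binomial coefficient counts the possible sets $P'$ inside a fixed set of size $2k$ containing $P$. By \eqref{eq:newton}, $e_q/e_h\le e_q^{1-h/q}=\Phi^{q'}$. Also $\binom{2q}{2q'}\le(\e q/q')^{2q'}$. Jensen's inequality now gives
\begin{equation}\label{eq:right}
\E\Psi'\le\tfrac{14}{3}\Psi,\qquad\E\Phi'\le\e^2(q/q')^2\,\Phi.
\end{equation}

\textit{Combining the levels.} The ratios $q/q'$ along the path multiply to $k$. Both $9$ and $\frac{14}3\e^2$ are less than $36$. By \eqref{eq:root}, \eqref{eq:left} and \eqref{eq:right}, the values in the last call satisfy
\[
\E\Psi\le2n^2\,9^\Delta,\qquad\E\Psi\cdot\E\Phi\le\e\,n^3\,36^\Delta\|K\|_F^2.
\]
Cauchy--Schwarz and \eqref{eq:leaf} yield
\[
\E\|K_{k-1}\|_F\le\sqrt{2\e}\;n^{3/2}\,6^\Delta\|K\|_F\le15n^{4.1}\|K\|_F.
\]
The last pool has at most four elements and hence at most six pairs. Given $(P,C)$, the mean of $Z_k(P,C)/d(T)=\Phi/\pi_k^2$ is therefore at most $6$. It follows that
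\[
\E\,\frac{\|K_{k-1}\|_F^2}{\pi_k^2}\le12\,\E\Psi\le24n^2\,9^\Delta\le(15n^{2.6})^2,
\]
which proves the second bound. For the growth factor, sum the first bound over $k$ and use $\|K\|_F\le2n\|K\|_{\max}$.

\vspace*{.3cm}
Each call needs only the block $(K/P)[C,C]$, of order at most $4r$. It obtains the blocks for its two subcalls in $O(r^3)$ operations. By Proposition \ref{prop:update}, it runs \textbf{Split} in $O(r^3\log^2r)$ operations. Summing over the recursion tree gives the stated cost.
\end{proof}

Applying the theorem to \eqref{eq:dilation} gives the version for general matrices.

\begin{corollary}\label{cor:general}
For a nonsingular $B\in\R^{b\times b}$, one can find in $O(b^3\log^2(2b))$ operations a random pivot order such that, for every $j$,
\[
\E\|B_{j-1}\|_F\le30b^{4.1}\|B\|_F,\qquad\E\,\frac{\|B_{j-1}\|_F}{|\pi_j|}\le30b^{2.6}.
\]
\end{corollary}

It remains to choose the panels cheaply. From now on $n$ is large, $b=\lceil n/\ln^3n\rceil$, $l=\lceil8b\ln n\rceil$, and $n'$ is the power of two in $[n,2n)$. For $b<m\le n$, we use the sketch
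\begin{equation}\label{eq:sketch}
\Omega=\frac1{5\sqrt n}\,G\Theta.
\end{equation}
Here $G$ is a standard Gaussian $b\times l$ matrix. The independent matrix $\Theta$ consists of the first $m$ columns of a subsampled randomized Hadamard transform. That transform is $\sqrt{n'/l}$ times $l$ distinct random rows of the orthogonal Walsh--Hadamard matrix of order $n'$, with random column signs. We use four known facts.
\begin{itemize}
\item If $Q$ is a fixed matrix with $b$ orthonormal columns and $4(\sqrt b+\sqrt{8\ln(bn')})^2\ln b\le l\le n'$, then $\sigma_b(\Theta Q)\ge0.4$ except with probability $O(1/b)$ \cite[Theorem 1.3]{Tro}. Our $l$ satisfies these conditions for large $n$.
\item $\|G\|_2\le3\sqrt l$ except with probability at most $\e^{-l/2}$ \cite{DS}.
\item A standard Gaussian $b\times b$ matrix $\Gamma$ satisfies $\Pr[\sigma_b(\Gamma)\le\delta/\sqrt b\,]\le2.35\,\delta$ \cite{SST}.
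\item For a $b\times m$ matrix $M$ of rank $b$, a set $J$ of $b$ columns can be drawn with probability $\det(M[:,J])^2/\det(MM^T)$ in $O(mb^2)$ operations \cite{HKPV}. We call $J$ a volume sample of $M$.
\end{itemize}

\begin{algorithm}[H]
\caption{$\textbf{PoolLU}(A)$. Computes an $LU$ factorization of a row and column permutation of $A$.}
\label{alg:lu}
\begin{algorithmic}[1]
\STATE Set $S=A$.
\WHILE{$S$ has order $m>b$}
\STATE Draw a fresh $\Omega$ as in \eqref{eq:sketch} and form $\hat S=\Omega S$. Restart if $\hat S$ has rank less than $b$.
\STATE Draw a volume sample $J$ of $\hat S$, then a volume sample $I$ of $S[:,J]^T$.
\STATE Order $B=S[I,J]$ by Corollary \ref{cor:general}, and perform these $b$ elimination steps on $S$.
\ENDWHILE
\STATE Order the remaining block by Corollary \ref{cor:general} and eliminate it.
\STATE Accept if $\|L\|_{\max}\le n^5$ and $\sum_k\|L[:,k]\|_\infty\|U[k,:]\|_\infty\le n^{17}\|A\|_{\max}$. Otherwise restart.
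\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:sketch}
Fix a nonsingular $S$ of order $m$, where $b<m\le n$. With probability $1-O(n^{-0.01})$, lines 3 and 4 of \textbf{PoolLU} satisfy the hypotheses of Proposition \ref{prop:panel} with $\gamma=n^{1.02}$, and $(\det B)^2\ge\kappa^{-b}e_b(S)$ with $\kappa=O((n/b)^4)$.
\end{lemma}

\begin{proof}
Every exceptional event below has probability $O(n^{-0.01})$. Since $\|\Theta\|_2\le\sqrt{2n/l}$, the bound on $\|G\|_2$ gives $\|\Omega\|_2\le1$. Write $\Theta Q=Q'R'$, where $Q'$ has orthonormal columns and $\sigma_b(R')\ge0.4$. Then $\Gamma=GQ'$ is standard Gaussian and $\Omega Q=\Gamma R'/(5\sqrt n)$. Taking $\delta=n^{-0.01}$ gives $\|(\Omega Q)^{-1}\|_2\le\gamma$ for large $n$.

The variable $(\det\Gamma)^2/b!$ is distributed as a product of independent variables $\chi_j^2/j$ for $1\le j\le b$. By convexity, $\E(\chi_j^2/j)^{-1/4}\le\E(\chi_1^2)^{-1/4}<2$. Markov's inequality gives $(\det\Gamma)^2\ge b!\,256^{-b}$ except with probability $2^{-b}$. By \eqref{eq:gram}, for an absolute constant $c>0$,
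\begin{equation}\label{eq:volume}
\det(\hat S\hat S^T)\ge(cb/n)^b\prod_{j\le b}\sigma_j(S)^2\ge(cb/n)^b\binom mb^{-1}e_b(S).
\end{equation}

Next, a volume sample $J$ of any $b\times m$ matrix $M$ of rank $b$ satisfies
\[
\E\|M[:,J]^{-1}M\|_F^2\le b+b(m-b)\le n^2,\qquad\E\,\frac{\det(MM^T)}{\det(M[:,J])^2}\le\binom mb.
\]
The first bound follows from Cramer's rule, since each set of $b$ columns arises from $b(m-b)$ others by one exchange. The second counts the possible samples.

Apply Markov's inequality to these bounds for $M=\hat S$ and for $M=S[:,J]^T$. This gives $\|V\|_2,\|X\|_2\le\gamma$, and it shows that each of the two determinant ratios is at most $2^b\binom mb$. Because $\|\Omega\|_2\le1$, we also have $\det(S[:,J]^TS[:,J])\ge\det(\hat S[:,J])^2$. Together with \eqref{eq:volume}, these bounds give
\[
(\det B)^2\ge4^{-b}(cb/n)^b\binom mb^{-3}e_b(S).
\]
The claim follows from $\binom mb\le(\e n/b)^b$.
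\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ such that the following holds for every nonsingular $A\in\R^{n\times n}$ with $n\ge n_0$. With probability one, \textbf{PoolLU} returns permutation matrices $\Pi_r,\Pi_c$ and a factorization $\Pi_rA\Pi_c=LU$ with
\[
\rho\le n^{17},\qquad\|L\|_{\max}\le n^5.
\]
Its expected number of operations is $\left(\frac23+O(1/\log^2n)\right)n^3$.
\end{theorem}

\begin{proof}
We have $A_k=\sum_{j>k}L[:,j]U[j,:]$, so every accepted factorization obeys the stated bounds. We show that a trial is accepted with probability $1-O(n^{-0.01}\log^3n)$.

\vspace*{.3cm}
There are $O(\log^3n)$ panels, and each uses fresh randomness. So with the stated probability, the conclusion of Lemma \ref{lem:sketch} holds for all of them. By Corollary \ref{cor:general}, Markov's inequality and a union bound, we may also assume that every block $B$, including the last, satisfies
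\begin{equation}\label{eq:goodblock}
\|B_{j-1}\|_F\le n^{5.2}\|B\|_F,\qquad\|B_{j-1}\|_F\le n^{3.7}|\pi_j|\qquad\text{for all }j.
\end{equation}
This fails with probability $O(n^{-0.1})$ per block.

Since $\kappa=O(\log^{12}n)$, Proposition \ref{prop:wilkinson} shows that every $S$ entering the loop has
\[
\sigma_b(S)\le\exp\!\big(O((\log\log n)^2)\big)\|A\|_2=n^{o(1)}\|A\|_2.
\]
By \eqref{eq:panel}, the Schur complement at each panel boundary has spectral norm at most $n^{3.06+o(1)}\|A\|_2$. Thus every block has $\|B\|_F\le n^{3.56+o(1)}\|A\|_2$. Combining \eqref{eq:panel}, \eqref{eq:inside} and \eqref{eq:goodblock}, we obtain for all $k$
\[
\|A_k\|_2\le5\gamma^6\,n^{5.2}\,n^{3.56+o(1)}\|A\|_2\le n^{15.88+o(1)}\|A\|_{\max}.
\]
The $k$th term in the acceptance test equals $\|A_{k-1}-A_k\|_{\max}$. The sum of the $n$ terms is therefore at most $n^{17}\|A\|_{\max}$ for large $n$.

On the columns $J$, the matrix $W$ is the identity and $S/B$ vanishes. So by \eqref{eq:inside}, a pivot column of $S_{j-1}$ is $X$ times a column of $B_{j-1}$. In the last block the same holds with $X$ the identity. Hence $\|L\|_{\max}\le\gamma n^{3.7}\le n^5$, and the trial is accepted.

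\vspace*{.3cm}
The search costs per panel are as follows.
\begin{center}
\begin{tabular}{ll}
$\Theta S$ by the fast Hadamard transform & $O(n^2\log n)$\\
$G(\Theta S)$ & $O(nb^2\log n)$\\
The two volume samples & $O(nb^2)$\\
Ordering $B$ & $O(b^3\log^2n)$
\end{tabular}
\end{center}
Over $O(n/b)$ panels these sum to $O(n^3/\log^2n)$. The elimination steps cost $\frac23n^3+O(n^2)$, and the test costs $O(n^2)$. The expected number of trials is $1+O(n^{-0.01}\log^3n)$, which gives the result.
\end{proof}

\begin{remark}
The sketches and diagonal scalings serve only to choose the permutations. The factors $L$ and $U$ are those of ordinary elimination on $\Pi_rA\Pi_c$. No fast matrix multiplication is used.
\end{remark}

\begin{remark}\label{rem:open}
Three questions remain open. Can the same guarantee be reached deterministically in $O(n^3)$ operations? Can it be reached at this cost with row interchanges only? Is there an analogue of Theorem \ref{thm:skew} for symmetric indefinite matrices, whose principal minors have both signs?
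\end{remark}

\section{Conclusion}
Polynomial growth can be guaranteed on every nonsingular matrix by interchanges alone, with the same leading operation count as partial pivoting. The same recursion gives polynomial growth for skew-symmetric elimination in nearly cubic time. Both results rest on splitting a volume sample exactly while keeping spare indices at every scale.

\vspace*{.3cm}
Besides the questions in Remark \ref{rem:open}, a useful next step would be to replace the polynomial arithmetic of Proposition \ref{prop:update} by a numerically stable update, and then to analyze the whole strategy in floating point.

\begin{thebibliography}{99}
\bibitem{AD} N. Anari and M. Derezi\'nski. Isotropy and log-concave polynomials: accelerated sampling and high-precision counting of matroid bases. In \emph{FOCS}, 2020.
\bibitem{BBL} J. Borcea, P. Br\"and\'en, and T. M. Liggett. Negative dependence and the geometry of polynomials. \emph{J. Amer. Math. Soc.}, 22, 2009.
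\bibitem{Bun} J. R. Bunch. A note on the stable decomposition of skew-symmetric matrices. \emph{Math. Comp.}, 38, 1982.
\bibitem{CK} A. Cortinovis and D. Kressner. Low-rank approximation in the Frobenius norm by column and row subset selection. \emph{SIAM J. Matrix Anal. Appl.}, 41, 2020.
\bibitem{DS} K. R. Davidson and S. J. Szarek. Local operator theory, random matrices and Banach spaces. In \emph{Handbook of the Geometry of Banach Spaces}, vol.~1, 2001.
\bibitem{DGR} J. Demmel, L. Grigori, and A. Rusciano. An improved analysis and unified perspective on deterministic and randomized low rank matrix approximations. arXiv preprint, 2019.
\bibitem{Der} M. Derezi\'nski. Fast determinantal point processes via distortion-free intermediate sampling. In \emph{COLT}, 2019.
\bibitem{DRVW} A. Deshpande, L. Rademacher, S. Vempala, and G. Wang. Matrix approximation and projective clustering via volume sampling. \emph{Theory Comput.}, 2, 2006.
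\bibitem{Fos} L. V. Foster. The growth factor and efficiency of Gaussian elimination with rook pivoting. \emph{J. Comput. Appl. Math.}, 86, 1997.
\bibitem{FS} G. S. Frandsen and P. Sankowski. Dynamic normal forms and dynamic characteristic polynomial. \emph{Theoret. Comput. Sci.}, 412, 2011.
\bibitem{GG} J. von zur Gathen and J. Gerhard. \emph{Modern Computer Algebra}. Cambridge University Press, 3rd edition, 2013.
\bibitem{GW} M. A. Gilles and H. Wilber. Low-rank approximation by randomly pivoted LU. arXiv:2601.22344, 2026.
\bibitem{HMT} N. Halko, P.-G. Martinsson, and J. A. Tropp. Finding structure with randomness. \emph{SIAM Rev.}, 53, 2011.
\bibitem{HKPV} J. B. Hough, M. Krishnapur, Y. Peres, and B. Vir\'ag. Determinantal processes and independence. \emph{Probab. Surv.}, 3, 2006.
\bibitem{HT} H. Huang and K. Tikhomirov. Average-case analysis of the Gaussian elimination with partial pivoting. \emph{Probab. Theory Related Fields}, 189, 2024.
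\bibitem{KS} A. Karczmarz and P. Sankowski. Sensitivity and dynamic distance oracles via generic matrices and Frobenius form. arXiv:2308.08870, 2023.
\bibitem{KDGG} A. Khabou, J. Demmel, L. Grigori, and M. Gu. LU factorization with panel rank revealing pivoting and its communication avoiding version. \emph{SIAM J. Matrix Anal. Appl.}, 34, 2013.
\bibitem{Lyo} R. Lyons. Determinantal probability measures. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 98, 2003.
\bibitem{MG} C. Melgaard and M. Gu. Gaussian elimination with randomized complete pivoting. arXiv:1511.08528, 2015.
\bibitem{SST} A. Sankar, D. A. Spielman, and S.-H. Teng. Smoothed analysis of the condition numbers and growth factors of matrices. \emph{SIAM J. Matrix Anal. Appl.}, 28, 2006.
\bibitem{SU} R. Shah and J. Urschel. Entry growth in Gaussian elimination. arXiv:2608.19189, 2026.
\bibitem{Tro} J. A. Tropp. Improved analysis of the subsampled randomized Hadamard transform. \emph{Adv. Adapt. Data Anal.}, 3, 2011.
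\bibitem{Urs} J. Urschel. On the growth factor of random matrices. arXiv:2610.06785, 2026.
\bibitem{Wil} J. H. Wilkinson. Error analysis of direct methods of matrix inversion. \emph{J. ACM}, 8, 1961.
\bibitem{ZO} N. L. Zamarashkin and A. I. Osinsky. On the existence of a nearly optimal skeleton approximation of a matrix in the Frobenius norm. \emph{Dokl. Math.}, 97, 2018.
\end{thebibliography}

\end{document}
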